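\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\norm}[1]{\|#1\|}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\kb}[2]{|#1\rangle\langle #2|}
\newcommand{\mc}{\mathcal}
\newcommand{\la}{\lambda}
\newcommand{\ep}{\varepsilon}
\newcommand{\hc}{\mathrm{h.c.}}
\newcommand{\ran}{\operatorname{ran}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\dG}{\mathrm{d}\Gamma}
\newcommand{\nn}{\mathsf{n}}

\title[The Heisenberg chain with impurities is QMA-complete]{The spin-1/2 Heisenberg chain with on-site impurities is QMA-complete}
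\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study a spin-1/2 chain with a fixed, translation invariant XYZ coupling and site-dependent magnetic fields. If two of the three couplings are non-zero, we prove that the fields can be chosen to reproduce the spectrum and dynamics of any nearest neighbor chain of any fixed local dimension, with a constant number of spins per simulated site. It follows that the local Hamiltonian problem on a line of qubits is QMA-complete, which was previously known only for local dimension at least eight. For the Heisenberg, XXZ and XX chains, fields bounded by a constant suffice. As an application, we show that the Hubbard chain in a local magnetic field is QMA-hard.
\end{abstract}

\maketitle

\section{Introduction}

Estimating the ground state energy of a local Hamiltonian is complete for QMA, the quantum analogue of NP \cite{KSV}. This remains true for two-body interactions \cite{KKR}, for qubits on a square lattice \cite{OT}, and for the two-dimensional Heisenberg and Hubbard models in local magnetic fields \cite{SV}; see \cite{CM} for a classification. In one dimension, chains with a constant spectral gap can be solved in polynomial time \cite{LVV}. Without a gap assumption, Aharonov, Gottesman, Irani and Kempe proved QMA-hardness for chains with 13 states per site \cite{AGIK}. Hallgren, Nagaj and Narayanaswami lowered this number to 8 and asked about local dimensions 2 through 7 \cite{HNN}. The question was raised again in \cite{RGN}, where quantum satisfiability is shown to be hard on chains in which qutrits alternate with much larger sites. The efficient universal simulator on a line of Zhou and Aharonov \cite{ZA} also uses 8 states per site, with interactions that vary from bond to bond. To our knowledge, no smaller local dimension has been reached.

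Here we settle the question for qubits, and hence for every local dimension. No variation of the interaction is needed. For either choice of sign, the ground state energy problem for
\begin{equation}\label{eq:intro}
\pm\sum_{x=1}^{N-1}\sigma_x\cdot\sigma_{x+1}+\sum_{x=1}^N b_x\cdot\sigma_x,\qquad b_x\in\mathbb R^3,\quad |b_x|\le C,
\end{equation}
is QMA-complete, where $C$ is an absolute constant. The precise statement is Corollary \ref{cor:qma}. It follows from Theorems \ref{thm:main} and \ref{thm:bounded}, which say that \eqref{eq:intro} simulates every nearest neighbor chain.

Our impurity setting follows the Lieb-Robinson bound of Gebert, Moon and Nachtergaele \cite{GMN}, whose mechanism resembles ours. Let a site carry a strong term $\la\sum_j\gamma_jP_j$ with simple spectrum, and split an adjacent interaction $\Phi$ into the pieces $P_j\Phi P_k$. The diagonal pieces transmit nothing across the site. The others are suppressed by $1/\la(\gamma_j-\gamma_k)$, and the suppressions from several impurities multiply. In \cite{GMN}, and in the later work \cite{Bal}, this gives upper bounds on propagation. We instead compute the surviving term and use it as a building block, in three ways. One impurity turns the uniform coupling into a weak link of adjustable strength. A run of bounded impurities produces an exponentially weak link. Finally, the pieces $P_j\Phi P_k$ receive \emph{different} weights, and this allows a single product $A\otimes A'$ to carry an arbitrary two-site interaction. The last point removes the main obstacle on a line of qubits, where only three such products cross each bond and there is no room to route an interaction around a site.

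We work in the framework of perturbative simulation developed in \cite{KKR,OT,BH,CMP}. Mediator spins frozen by a strong field appear in \cite{OT,SV}, encodings by local constraints in \cite{KSV,BH}, and gadgets of logarithmic length in \cite{MS}. The ingredients we believe to be new are the production of ferromagnetic links (Section \ref{ss:ferro}), of arbitrary on-site terms (Section \ref{ss:onsite}), and of arbitrary interactions (Section \ref{ss:general}) without leaving the line.

In Section \ref{ss:hubbard} we apply the result to the Hubbard chain, and obtain a one-dimensional version of the hardness theorem of \cite{SV}.

\section{Preliminaries and Notation}\label{sec:prelim}

A \emph{chain Hamiltonian} of local dimension $d$ is an operator
\[
H=\sum_{x=1}^n h_x+\sum_{x=1}^{n-1}h_{x,x+1}
\]
on $(\mathbb C^d)^{\otimes n}$, $n\ge2$, with Hermitian \emph{on-site terms} $h_x$ and \emph{links} $h_{x,x+1}$. Constants are included in the on-site terms. We write $E_1(H)\le E_2(H)\le\dots$ for its eigenvalues. A \emph{block isometry} is a map $V=V_1\otimes\dots\otimes V_n$, where $V_x$ is an isometry from site $x$ into the $x$-th of $n$ consecutive intervals partitioning another chain.

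Let $\sigma=(\sigma^1,\sigma^2,\sigma^3)$ be the Pauli matrices, with $\sigma^3\ket0=\ket0$. For $J\in\mathbb Q^3$ and fields $b_x\in\mathbb R^3$ we define
\begin{equation}\label{eq:model}
H_N(b)=\sum_{x=1}^{N-1}\sum_{\alpha=1}^3J_\alpha\sigma^\alpha_x\sigma^\alpha_{x+1}+\sum_{x=1}^Nb_x\cdot\sigma_x .
\end{equation}

The \emph{ground state energy problem} for a class of Hamiltonians is the following. Given $H$ in the class, with terms of polynomially bounded norm, and numbers $a<a'$ whose difference is at least an inverse polynomial in the number of sites, decide whether $E_1(H)\le a$ or $E_1(H)\ge a'$, promised that one of these holds. For chain Hamiltonians this problem lies in QMA \cite{KSV}. The only hardness result we use is the following.

\begin{theorem}[\cite{HNN}]\label{thm:HNN}
The ground state energy problem for chain Hamiltonians of local dimension $8$ is QMA-complete.
\end{theorem}

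We use a notion of simulation that is easy to iterate. A \emph{family} is a set of chain Hamiltonians of one local dimension. A member $H$ has \emph{size at most} $M\ge2$ if $H\ge1/M$ and if $n$, the norms of its terms, and the parameters used to describe it are at most $M$.

\begin{definition}\label{def:sim}
We write $\mc F\succ\mc G$ if there is a constant $C$ with the following property. For every $H\in\mc G$ of size at most $M$ and every $\delta\in(0,1)$, one can compute, in time polynomial in $M/\delta$ and the input length, an $H'\in\mc F$ of size at most $(M/\delta)^C$ such that
\begin{equation}\label{eq:sim}
\norm{(H')^{-1}-VH^{-1}V^*}\le\delta
\end{equation}
for a block isometry $V$ with blocks of length at most $C$.
\end{definition}

By the triangle inequality, $\succ$ is transitive. Conjugation by on-site unitaries can be absorbed in $V$. Also,
\begin{equation}\label{eq:pert}
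\norm{\tilde H-H}\le \delta/(2M^2)\quad\Longrightarrow\quad \tilde H>0\ \text{ and }\ \norm{\tilde H^{-1}-H^{-1}}\le\delta .
\end{equation}
Our constructions involve only arithmetic, elementary functions and diagonalization of matrices of bounded dimension. These can be done in polynomial time with any inverse polynomial residual, which \eqref{eq:pert} absorbs. We will not comment on rounding again.

\begin{assumption}\label{ass}
Throughout, $J$ is fixed and at least two of its entries are non-zero.
\end{assumption}

\section{Main results}

Our main theorem states that \eqref{eq:model} is a universal chain.

\begin{theorem}\label{thm:main}
For every $d\ge2$ there is a constant $C=C(J,d)$ such that the following holds. Let $H$ be a chain Hamiltonian on $n$ sites of dimension $d$, with terms of norm at most $1$, and let $\ep\in(0,1)$. Then there are fields $b$, numbers $\kappa\ge1$ and $c$, and a block isometry $V$ into a chain of $N$ spins, with blocks of length at most $C$ and
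\[
\kappa\le(n/\ep)^C,\qquad |b_x|\le(n/\ep)^C,
\]
such that $\tilde H=\kappa H_N(b)+c$ satisfies:
\begin{enumerate}
\item[(i)] $|E_j(\tilde H)-E_j(H)|\le\ep$ for $j\le d^n$, and $E_j(\tilde H)\ge1/\ep$ for $j>d^n$;
\item[(ii)] $\norm{e^{-it\tilde H}V-Ve^{-itH}}\le\ep(1+|t|)$ for all $t\in\mathbb R$.
\end{enumerate}
The data $(b,\kappa,c)$ can be computed in time polynomial in $n/\ep$ and the input length.
\end{theorem}

When the coupling has an axis of symmetry, large fields can be traded for a logarithmic factor in the length.

\begin{theorem}\label{thm:bounded}
Suppose $J_1=J_2\ne0$. Then Theorem \ref{thm:main} also holds with blocks of length at most $C\log(n/\ep)$ and with $|b_x|\le C_0$, where $C_0$ depends only on $J$.
\end{theorem}

We prove Theorem \ref{thm:main} by a bounded number of simulations, each of which enlarges the set of available terms. The constant $C$ obtained in this way is very large, and we make no attempt to optimize it.

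Assumption \ref{ass} is necessary for QMA-hardness unless $\mathrm{QMA}\subset\mathrm{AM}$. Indeed, if only $J_3$ is non-zero, on-site rotations about the third axis make all off-diagonal entries of $H_N(b)$ non-positive. For such Hamiltonians the ground state energy problem lies in AM \cite{BDOT}. We do not determine the exact complexity of this remaining Ising case.

\begin{corollary}\label{cor:qma}
The ground state energy problem for $H_N(b)$ is QMA-complete. If $J_1=J_2\neq0$, this remains true under the restriction $|b_x|\le C_0$. In particular, the ground state energy problem for chain Hamiltonians is QMA-complete in every local dimension $d\ge2$.
\end{corollary}

\begin{proof}
Rescale an instance of Theorem \ref{thm:HNN} so that its terms have norm at most $1$. Apply Theorem \ref{thm:main} or \ref{thm:bounded} with $\ep\le(a'-a)/4$. The thresholds $(a+\ep-c)/\kappa$ and $(a'-\ep-c)/\kappa$ for $H_N(b)$ differ by an inverse polynomial. For $d>2$, extend each term by zero to the extra levels, and give these levels an on-site energy equal to three times the largest norm of a term. This does not change $E_1$.
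\end{proof}

\section{Proofs}

\subsection{Auxiliary results}\label{ss:aux}

The following Schur complement estimate is the static counterpart of the integration by parts in \cite{GMN}. It is a variant of the first and second order reductions of \cite{BH}, and is proved in the appendix.

\begin{lemma}\label{lem:schur}
Let $P$ be an orthogonal projection on a finite-dimensional space and $Q=1-P$. Let $H>0$ act on $\ran P$, let $K>0$ act on $\ran Q$, and let $W:\ran P\to\ran Q$. Suppose $\norm{H^{-1}},\norm{K^{-1}},\norm W\le M$ with $M\ge1$, and $\la^{-1/2}\le\eta\le(24M^5)^{-1}$. If $H'$ is Hermitian and each of
\begin{equation}\label{eq:blocks}
\norm{PH'P-H-W^*K^{-1}W},\qquad\norm{\la^{-1/2}QH'P-W},\qquad\norm{\la^{-1}QH'Q-K}
\end{equation}
is at most $\eta$, then $H'>0$ and $\norm{(H')^{-1}-H^{-1}P}\le50M^6\eta$.
\end{lemma}

Mostly we need a special case. Let $K\ge0$ have kernel $\ran P$, and let $U,Y$ be Hermitian with $PYP=0$. Then the lemma applies to
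\begin{equation}\label{eq:second}
H'=\la K+\la^{1/2}Y+U,\qquad H=PUP-PYK^{-1}YP,
\end{equation}
with $W=QYP$ and $\eta=(1+\norm Y+\norm U)\la^{-1/2}$. In each use, $\ran P$ is the range of a block isometry, and $\norm U$, $\norm Y$ and the inverse gap of $K$ are polynomially bounded. Hence a polynomially large $\la$ gives \eqref{eq:sim}. When $Y=0$, we say that we \emph{compress} to the kernel of $K$.

\subsection{Isolated impurities}\label{ss:isolated}

In this subsection and the next, all qubit families have arbitrary on-site terms. For a real symmetric $3\times3$ matrix $T$, let $\mc U(T)$ be the family with links $\kappa\,\sigma_x\cdot T\sigma_{x+1}$, where $\kappa\ge1$ does not depend on $x$. For a unit vector $\nu\in\mathbb R^3$, set $\Pi(\nu)=1-\nu\nu^{\mathsf T}$. Let $\mc I(T)$ be the family with links
\[
-w_x\,\sigma_x\cdot T\,\Pi(\nu_x)\,T\sigma_{x+1},\qquad w_x\ge0,\quad|\nu_x|=1 .
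\]

\begin{lemma}\label{lem:impurity}
$\mc U(T)\succ\mc I(T)$.
\end{lemma}

\begin{proof}
By \eqref{eq:pert} we may assume that all $w_x$ are at least an inverse polynomial. Insert an impurity spin $x'$ between $x$ and $x+1$, and set
\[
K=\sum_x\frac{1-\nu_x\cdot\sigma_{x'}}{w_x},\qquad Y=\sum_x(\sigma_{x'}-\nu_x)\cdot T(\sigma_x+\sigma_{x+1}).
\]
For on-site $U$, the operator $H'$ in \eqref{eq:second} belongs to $\mc U(T)$, with $\kappa=\la^{1/2}$. In $\ker K$ each impurity is polarized along $\nu_x$, so $PYP=0$. The $x$-th term of $YP$ flips exactly the impurity $x'$, at energy cost $2/w_x$. Therefore
\[
PYK^{-1}YP=\sum_x\frac{w_x}2\,\big(z_x\cdot T(\sigma_x+\sigma_{x+1})\big)^*\big(z_x\cdot T(\sigma_x+\sigma_{x+1})\big),
\]
where $z_x=\langle-\nu_x|\sigma|\nu_x\rangle\in\mathbb C^3$. Since $\operatorname{Re}(\bar z_xz_x^{\mathsf T})=\Pi(\nu_x)$, the cross terms equal $w_x\,\sigma_x\cdot T\Pi(\nu_x)T\sigma_{x+1}$. The other terms are on-site, and are cancelled by the choice of $U$.
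\end{proof}

Let $\mc P$ be the family of \emph{planar} chains, whose links are arbitrary real combinations of $\sigma^\alpha_x\sigma^\beta_{x+1}$ with $\alpha,\beta\in\{1,3\}$.

\begin{lemma}\label{lem:planar}
$\mc U(\diag J)\succ\mc P$.
\end{lemma}

\begin{proof}
A cyclic permutation of the axes is a rotation, so we may assume $J_1J_3\ne0$. Put $T'=\diag(J_1^2,0,J_3^2)$. Taking $\nu_x=e_2$ shows that $\mc I(\diag J)\supset\mc U(-T')$. By two applications of Lemma \ref{lem:impurity}, $\mc U(\diag J)\succ\mc I(-T')$. The restriction of $w\Pi(\nu)$ to the $(1,3)$-plane is an arbitrary positive semidefinite $2\times2$ matrix, and $T'$ is invertible on that plane. Thus $\mc I(-T')$ contains all planar chains whose coefficient matrices are negative semidefinite.

Now let a planar chain have arbitrary coefficient matrices $G_x$. Starting from $O_1=1$, use the polar decomposition to choose $O_{x+1}\in\mathrm O(2)$ with $O_x^{\mathsf T}G_xO_{x+1}\le0$. Each $O_x$ extends to the rotation $O_x\oplus\det O_x$ of $\mathbb R^3$, which is implemented by an on-site unitary.
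\end{proof}

\subsection{Ferromagnetic links}\label{ss:ferro}

So far each link involves only two spin components. We recover the third in two steps. Let $\mc O$ be the family in which $h_{x,x+1}$ is an arbitrary real combination of $\sigma_x^\alpha\sigma_{x+1}^\beta$ with $\alpha,\beta$ in $\{1,3\}$, $\{2,3\}$ or $\{1,2\}$, according as $x\equiv1,2$ or $0\pmod3$. The planes of consecutive links are orthogonal.

\begin{lemma}\label{lem:twist}
$\mc P\succ\mc O$.
\end{lemma}

\begin{proof}
Group the spins in pairs. The projection $\kb{10}{10}$ on a pair is a combination of $\sigma^3\otimes\sigma^3$ and on-site terms. We may therefore compress each pair to the span of $\ket{00},\ket{01},\ket{11}$. The fields and the term $\sigma^1\otimes\sigma^1$ inside a pair give every Hermitian $3\times3$ matrix whose $(00,11)$ entry is real. Up to scalar factors and constants, $\sigma^3$ and $\sigma^1$ of the right and left spin become
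\begin{align*}
R_1&=\kb{00}{00},& R_2&=\kb{00}{01}+\hc,\\
L_1&=\kb{11}{11},& L_2&=\kb{11}{01}+\hc
\end{align*}
So $\mc P$ simulates the three-level chains with these on-site terms and with links in the real span of the $R_i\otimes L_j$.

Let $a=1-1/\sqrt2$ and $a'=(1-2a^2)^{1/2}$. Consider the orthonormal vectors
\[
u=\tfrac1{\sqrt2}\big(\ket{00}-\ket{11}\big),\qquad v=a\ket{00}+ia'\ket{01}+a\ket{11}.
\]
The projection onto their orthogonal complement has the real $(00,11)$ entry $\frac12-a^2$, so we may compress to their span. We have $\frac12(\frac12-a^2)=a/\sqrt2$. In the basis $(u,v)$, and up to additive constants, this gives
\[
R_1\mapsto\tfrac a{\sqrt2}(\sigma^3+\sigma^1),\qquad L_1\mapsto\tfrac a{\sqrt2}(\sigma^3-\sigma^1),\qquad R_2\mapsto-\tfrac{a'}{\sqrt2}\sigma^2,\qquad L_2\mapsto\tfrac{a'}{\sqrt2}\sigma^2 .
\]
Together with the identity these span all on-site terms. The links are now arbitrary elements of $\operatorname{span}\{\sigma^2,\sigma^3+\sigma^1\}\otimes\operatorname{span}\{\sigma^2,\sigma^3-\sigma^1\}$. The two planes used at a site have orthogonal normals. Any orthonormal pair in $\mathbb R^3$ can be rotated to any other, so on-site unitaries turn this family into $\mc O$.
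\end{proof}

Let $\mathbf S=(S^1,S^2,S^3)$ be the spin-$S$ matrices, and $S^\pm=S^1\pm iS^2$. Let $\mc T_k(S)$ be the real space of Hermitian polynomials of degree at most $k$ in $S^1,S^2,S^3$. We denote by $\mc F(S,k)$ the family of spin-$S$ chains with on-site terms in $\mc T_k(S)$ and ferromagnetic links $-j_x\,\mathbf S_x\cdot\mathbf S_{x+1}$, $j_x\ge0$.

\begin{proposition}\label{prop:ferro}
$\mc O\succ\mc F(\frac12,1)$.
\end{proposition}

\begin{proof}
Conjugate every second site of a chain in $\mc F(\frac12,1)$ by $\sigma^1$. Up to on-site terms, its links become
\begin{equation}\label{eq:targetlink}
-\tfrac{j_x}2\big(\kb{00}{11}+\hc\big)-j_x\kb{10}{10}.
\end{equation}

Group the spins of a chain in $\mc O$ in triples. Using the $\sigma^3\otimes\sigma^3$ terms, we penalize $\ket{11}$ on the first two spins of a triple and $\ket{01}$ on the last two. Compressing leaves the four states
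\[
\ket0:=\ket{000},\qquad\ket1:=\ket{010},\qquad\ket\ell:=\ket{100},\qquad\ket r:=\ket{011}.
\]
The fields give all diagonal matrices and all Hermitian matrices on the span of $\ket0,\ket1$. The term $\sigma^1\otimes\sigma^1$ on the first two spins gives $\kb\ell1+\hc$, and $-\sigma^2\otimes\sigma^2$ on the last two gives $\kb r0+\hc$ The operator $\kb10$ on the last spin becomes $R=\kb r1$, and on the first spin it becomes $L=\kb\ell0$. The links between triples lie in the $(1,2)$-plane. They therefore give all real combinations of $R\otimes L+\hc$ and $R\otimes L^*+\hc$ It suffices to simulate \eqref{eq:targetlink} by such four-level chains.

Let $\la$ be large, $s=\la^{-3/8}$ and $c=(1-s^2)^{1/2}$. We use the orthonormal basis
\[
\ket{\tilde0}=c\ket0+s\ket r,\quad\ket{\tilde1}=c\ket1+s\ket\ell,\quad\ket{\tilde r}=c\ket r-s\ket0,\quad\ket{\tilde\ell}=c\ket\ell-s\ket1 .
\]
The projection $p$ onto the span of $\ket{\tilde0},\ket{\tilde1}$ is an available on-site term, and
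\begin{equation}\label{eq:ports}
pRp=sc\kb{\tilde0}{\tilde1},\qquad pLp=sc\kb{\tilde1}{\tilde0},\qquad\norm{R^*p}=\norm{L^*p}=s .
\end{equation}
Set $K=\sum_x(1-p_x)$, $P=\prod_xp_x$ and
\[
H'=\la K+\sum_x(2\la j_x)^{1/2}\big(R_xL_{x+1}+\hc\big)-\sum_x\frac{j_x}{2s^2c^2}\big(R_xL^*_{x+1}+\hc\big)+U .
\]
Here $U$ is a sum of on-site terms on the span of $\ket0,\ket1$. Compression by $p$ multiplies their matrices by $c^2$, so $PUP$ is an arbitrary sum of on-site terms. Let
\[
W=\sum_x(2j_x)^{1/2}\,\kb{\tilde r\tilde\ell}{\tilde1\tilde0}_{x,x+1}\,P .
\]
The $x$-th term excites exactly the sites $x$ and $x+1$. Hence $W^*K^{-1}W=\sum_xj_x\kb{\tilde1\tilde0}{\tilde1\tilde0}_{x,x+1}$.

We check \eqref{eq:blocks}, with implied constants polynomial in $M$. By \eqref{eq:ports},
\[
PH'P=PUP-\sum_x\tfrac{j_x}2\big(\kb{\tilde0\tilde0}{\tilde1\tilde1}+\hc\big)_{x,x+1}+O(\la^{1/2}s^2).
\]
Next, $(R\otimes L+\hc)(p\otimes p)=\kb{\tilde r\tilde\ell}{\tilde1\tilde0}+O(s)$, while $(R\otimes L^*+\hc)(p\otimes p)=O(s)$. Thus
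\[
\la^{-1/2}QH'P=W+O(s+\la^{-1/2}s^{-1}),\qquad\la^{-1}QH'Q=K+O(\la^{-1/2}+\la^{-1}s^{-2}).
\]
All three errors are $O(\la^{-1/8})$. Lemma \ref{lem:schur} now yields the links \eqref{eq:targetlink} with arbitrary on-site terms.
\end{proof}

\subsection{On-site terms of higher degree}\label{ss:onsite}

We recall that, under rotations, the operators on a spin $S$ decompose into irreducible subspaces of spin $\ell=0,\dots,2S$. Each occurs once, with highest weight vector $(S^+)^\ell$. For $k\le2S$, the complexification of $\mc T_k(S)$ is the sum of those with $\ell\le k$.

We regard a spin $S$ as the symmetric subspace of $2S$ qubits. Ferromagnetic links on a block of spins are minimized exactly on the symmetric subspace of all its qubits, which is the multiplet of maximal total spin. Write $(m)_i=m(m-1)\cdots(m-i+1)$. The $i$-th power of the raising operator of $m$ qubits is a sum of $(m)_i$ products of raising operators on distinct qubits. All products of a given length have the same compression to a symmetric subspace. This gives the coefficients used below.

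\begin{proposition}\label{prop:degree}
Let $1\le k\le2S$ and $r=(k+1)^2$. Then $\mc F(S,k)\succ\mc F(2rS,k+1)$.
\end{proposition}

\begin{proof}
On a pair of spins $S$, let $K_0=(S^2-\mathbf S_1\cdot\mathbf S_2)/(2S)$. This operator vanishes on total spin $2S$, equals $1$ on total spin $2S-1$, and is larger otherwise. Let $p$ project onto its kernel. For an operator $A$ on one spin, put $\hat A=A\otimes1-1\otimes A$. Exchange symmetry gives $p\hat Ap=0$. Define
\[
\beta(A,B)=\tfrac12\,p\big(\hat AK_0^{-1}\hat B+\hat BK_0^{-1}\hat A\big)p .
\]
This is a symmetric, bilinear, rotation covariant map into the operators on a spin $2S$. Let $\mc B$ be the real span of $\beta(A,B)$ for $A,B\in\mc T_k(S)$. We first show that
\begin{equation}\label{eq:span}
\mc T_{k+1}(2S)\subset\mc B+\mc T_1(2S).
\end{equation}

Take $A=(S^+)^\ell$ with $1\le\ell\le k$, and $B=S^+$. Since $\hat B$ is a component of a vector operator and $p\hat Bp=0$, it connects $\ran p$ only to total spin $2S-1$. Since also $[\hat A,\hat B]=0$, we get $\beta(A,B)=p\hat A\hat Bp$. With $m=2S$ and $S^+_{\rm tot}=S_1^++S_2^+$,
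\[
p\,(S_1^+)^i(S_2^+)^{j}p=\frac{(m)_i(m)_j}{(2m)_{i+j}}\,(S^+_{\rm tot})^{i+j}p .
\]
Consequently
\[
\beta\big((S^+)^\ell,S^+\big)=2\,\frac{(m)_{\ell+1}-m\,(m)_\ell}{(2m)_{\ell+1}}\,(S^+_{\rm tot})^{\ell+1}p=-\frac{2\ell\,(m)_\ell}{(2m)_{\ell+1}}\,(S^+_{\rm tot})^{\ell+1}p .
\]
The coefficient is non-zero because $\ell\le m$. The complexification of $\mc B$ is rotation invariant, so it contains the irreducible subspaces of spin $2,\dots,k+1$. This proves \eqref{eq:span}.

Second order terms have a definite sign, which we deal with next. Let $A_1,\dots,A_r$ be a Hilbert-Schmidt orthonormal basis of $\mc T_k(S)$. The sum $\sum_i\beta(A_i,A_i)$ is rotation invariant, hence a constant. Any element of $\mc B$ has the form $-\sum_{i,j}G_{ij}\beta(A_i,A_j)$ with $G$ real and symmetric. Replacing $G$ by $G+\norm G$ changes this element by a constant. Setting $B_i=\sum_j\big((G+\norm G)^{1/2}\big)_{ij}A_j$, we conclude from \eqref{eq:span} that every $h\in\mc T_{k+1}(2S)$ can be written as
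\begin{equation}\label{eq:sum}
h=h^{(1)}-\sum_{i=1}^r\beta(B_i,B_i),\qquad h^{(1)}\in\mc T_1(2S),\quad B_i\in\mc T_k(S).
\end{equation}
Here $\norm{h^{(1)}}$ and $\norm{B_i}^2$ are bounded by a constant times $\norm h$.

Let $\mc F'$ be the family of spin-$2S$ chains with ferromagnetic links and on-site terms in $-\beta(B_x,B_x)+\mc T_1(2S)$, where $B_x\in\mc T_k(S)$. Group the spins of a chain in $\mc F(S,k)$ in pairs, and apply \eqref{eq:second} with $K=\sum_x(K_0)_x$ and $Y=\sum_x\hat B_x$. Let $U$ contain the links between pairs and the terms of degree at most one. The $x$-th term of $YP$ excites only the $x$-th pair, so $PYK^{-1}YP=\sum_x\beta(B_x,B_x)$. Since $p\mathbf S_1p=p\mathbf S_2p=\frac12\mathbf S_{\rm tot}\,p$, we obtain $\mc F(S,k)\succ\mc F'$.

Finally, group the sites of a chain in $\mc F'$ in blocks of $r$, and compress each block to total spin $2rS$ by ferromagnetic links. The links between blocks remain ferromagnetic and are divided by $r^2$. The compression of on-site operators is the same covariant map for each of the $r$ sites. It sends $(S^+)^\ell$ to $(2m)_\ell/(2mr)_\ell$ times $(S^+_{\rm tot})^\ell$. As $k+1\le2m$, it maps $\mc T_{k+1}(2S)$ bijectively onto $\mc T_{k+1}(2rS)$. Given a target on-site term, write its preimage as in \eqref{eq:sum} and place one summand on each site of the block. Thus $\mc F'\succ\mc F(2rS,k+1)$.
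\end{proof}

By induction, $\mc F(\frac12,1)\succ\mc F(S_k,k)$ for every $k$, where $S_1=\frac12$ and $S_{k+1}=2(k+1)^2S_k$. The condition $k\le2S_k$ holds at every step.

Let $\mc R(D)$ be the family of local dimension $D$ with arbitrary on-site terms and links $-jA_x\otimes A_{x+1}$, where $j\ge0$, $A_x=A_x^*$ and $\norm{A_x}\le1$. Each site couples to both of its neighbors through the same operator.

\begin{lemma}\label{lem:rankone}
$\mc F(S_k,k)\succ\mc R(D)$ for $k=8D$.
\end{lemma}

\begin{proof}
Let $S=S_k$, and let $\ket i$ be the eigenvector of $\Lambda=S-S^3$ with eigenvalue $i$. Compress to the kernel of $\prod_{i=0}^{4D-1}(\Lambda-i)^2\in\mc T_k(S)$. For $0\le i'\le i<4D$, the matrix $\kb i{i'}$ is the compression of $(S^-)^{i-i'}f(\Lambda)$ for an interpolation polynomial $f$ of degree $4D-1$. The total degree is less than $k$. Hence all on-site terms on these $4D$ levels are available.

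We may assume that the $A_x$ are diagonal. Compress site $x$ once more, to the span of
\[
v_i=\cos\theta_i\,\ket{2i}+\sin\theta_i\,\ket{2i+2D},\qquad i=0,\dots,D-1 .
\]
Only even levels occur, so $S^1$ and $S^2$ compress to zero. The compression of $\Lambda$ is diagonal, and its $i$-th entry can be any number in $[2i,2i+2D]\supset[2D-2,2D]$. Choose the angles so that it equals $2D-1+A_x$. Then $-j\,\mathbf S_x\cdot\mathbf S_{x+1}$ becomes $-jA_x\otimes A_{x+1}$ plus on-site terms, which we cancel.
\end{proof}

\subsection{General interactions}\label{ss:general}

Let $\mc G(d)$ be the family of all chain Hamiltonians of local dimension $d$. We now use strong on-site terms with many distinct levels.

\begin{proposition}\label{prop:multiplex}
$\mc R\big(d(r+1)\big)\succ\mc G(d)$ for $r=3d^2$.
\end{proposition}

\begin{proof}
Partition $\{1,\dots,r\}$ into sets $I_0,I_1,I_2$ of size $d^2$, with indices read modulo $3$. Expanding the first tensor factor in a basis of Hermitian matrices, write
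\[
-h_{x,x+1}=\sum_{a\in I_x}G_{x,a}\otimes G_{x+1,a}
\]
with Hermitian factors. This defines $G_{x,a}$ for $a\in I_{x-1}\cup I_x$, or for one of these sets at the ends of the chain. Set all other $G_{x,a}$ to zero. Sites $x$ and $x+1$ then share only the indices in $I_x$, so the sum may be extended to all $a\le r$.

The matrix $\Omega_{il}=1/(i+l)=\int_0^1t^{i+l-1}dt$, $1\le i,l\le r$, is positive definite. Set
\[
F_{x,i}=\sum_a(\Omega^{-1/2})_{ia}\,G_{x,a}+\mu,
\]
with $\mu$ so large that all $F_{x,i}\ge0$. Then
\begin{equation}\label{eq:hilbert}
\sum_{i,l=1}^r\frac{F_{x,i}\otimes F_{x+1,l}}{i+l}=-h_{x,x+1}+\text{on-site terms}.
\end{equation}

On each site $\mathbb C^d\otimes\mathbb C^{r+1}$, define
\[
K_x=1\otimes\sum_{i=0}^ri\,\kb ii,\qquad A_x=\sum_{i=1}^rF_{x,i}^{1/2}\otimes\big(\kb i0+\kb0i\big).
\]
Apply \eqref{eq:second} with $K=\sum_xK_x$, $Y=-\sum_xA_xA_{x+1}$ and on-site $U$. After moving a common scalar from the $A_x$ into $j$, we have $H'\in\mc R(d(r+1))$. Clearly $PYP=0$. The $x$-th term of $YP$ excites exactly the sites $x$ and $x+1$, so different links do not interfere. Its component with levels $(i,l)$ has amplitude $-F_{x,i}^{1/2}\otimes F_{x+1,l}^{1/2}$ and energy $i+l$. Hence $PYK^{-1}YP$ is the sum over $x$ of \eqref{eq:hilbert}. Choosing $U$ to supply the correct on-site terms completes the proof.
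\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
With $D=d(3d^2+1)$ and $k=8D$, we have shown that
\begin{equation}\label{eq:chain}
\mc U(\diag J)\succ\mc P\succ\mc O\succ\mc F(\tfrac12,1)\succ\mc F(S_k,k)\succ\mc R(D)\succ\mc G(d).
\end{equation}
Let $G=H+3n$, so that $1\le G\le5n$, and let $\delta=\ep/(50n^2)$. By \eqref{eq:chain} there are a positive operator $G'=\kappa H_N(b)+c'$ and a block isometry $V$, obeying the stated bounds, with
\begin{equation}\label{eq:final}
\norm{(G')^{-1}-VG^{-1}V^*}\le\delta .
\end{equation}
Put $\tilde H=G'-3n$.

For $j\le d^n$, Weyl's inequality gives $|E_j(G')^{-1}-E_j(G)^{-1}|\le\delta$. Hence $E_j(G')\le10n$ and $|E_j(G')-E_j(G)|\le50n^2\delta=\ep$. For $j>d^n$ it gives $E_j(G')\ge1/\delta$. This proves (i).

Let $V'=(G')^{-1}VG$. By \eqref{eq:final}, $\norm{V'-V}\le5n\delta$. Moreover $G'V'-V'G=(V-V')G$ has norm at most $25n^2\delta$. Duhamel's formula yields
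\[
\norm{e^{-itG'}V-Ve^{-itG}}\le10n\delta+25n^2\delta|t|,
\]
which implies (ii).
\end{proof}

\subsection{Runs of bounded impurities}\label{ss:runs}

We now replace large fields by runs of $L-1$ bounded impurities, whose suppression factors multiply. Write $\mathsf a_x=\kb01_x$ and $\nn_x=\mathsf a_x^*\mathsf a_x$.

\begin{proof}[Proof of Theorem \ref{thm:bounded}]
By \eqref{eq:chain} for the couplings $(-\frac12,-\frac12,0)$, and the argument following \eqref{eq:final}, it is enough to achieve \eqref{eq:sim} for
\[
H=-\kappa_0\sum_{j=1}^{n-1}(\mathsf a_j^*\mathsf a_{j+1}+\hc)+\sum_{j=1}^nu_j
\]
of size at most $M$, with $\kappa_0\ge1$ and on-site $u_j$. We must use bounded fields, a polynomially bounded prefactor, and blocks of length $O(\log(M/\delta))$.

Rescale $H_N(b)$ and, if necessary, rotate every second spin by $\pi$ about the third axis. Up to bounded on-site terms, its links become $-(\mathsf a_x^*\mathsf a_{x+1}+\hc)+\Delta\nn_x\nn_{x+1}$, where $\Delta=2J_3/|J_1|$. Constants in the rest of this proof depend only on $\Delta$.

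\emph{One particle.} Let $N=(n+1)L-1$, and call the sites $jL$, $1\le j\le n$, \emph{wells}. Define $\gamma>0$ by $2\cosh\gamma=B:=3+6|\Delta|$. Put $v_x=B$ away from the wells, and $v_x=2\sinh(\gamma(L-1))/\sinh(\gamma L)$ at the wells. On $\ell^2(\{1,\dots,N\})$, with basis $\delta_x$, let $h$ be the potential $v$ minus the adjacency matrix. Set
\[
\varphi_j(x)=\frac{\sinh\big(\gamma(L-|x-jL|)_+\big)}{\sinh(\gamma L)},\qquad\tau=\frac{\sinh\gamma}{\sinh(\gamma L)} .
\]
Then $\varphi_j(iL)=\delta_{ij}$ and $0\le\varphi_j(x)\le e^{-\gamma|x-jL|}$. Direct substitution gives
\begin{equation}\label{eq:quasi}
h\varphi_j=-\tau\big(\delta_{(j-1)L}+\delta_{(j+1)L}\big),\qquad\delta_0=\delta_{(n+1)L}=0 .
\end{equation}
Note that $\tau$ is comparable to $e^{-\gamma L}$, and that $\varphi_j(x)\varphi_{j+1}(y)=O(\tau)$ for $|x-y|\le1$. The number $g=\norm{\varphi_j}^2\ge1$ is bounded and independent of $j$. We take $L$ so large that $N\tau$ is small.

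Let $\Phi e_j=\varphi_j$, so that $\Phi^*\Phi=g+O(L\tau)$. Let $\tilde\Phi=\Phi(\Phi^*\Phi)^{-1/2}$ and $\pi=\tilde\Phi\tilde\Phi^*$. If $\mathsf A$ is the adjacency matrix of $\{1,\dots,n\}$, then \eqref{eq:quasi} gives
\begin{equation}\label{eq:onep}
\tilde\Phi^*h\tilde\Phi=-\frac\tau g\,\mathsf A+O(L\tau^2),\qquad\norm{h\pi}=O(\tau),\qquad h\ge(B-2)(1-\pi)-2\tau .
\end{equation}
To see the last bound, write $f=f_0+\sum_jf(jL)\varphi_j$, where $f_0$ vanishes at the wells. By \eqref{eq:quasi} the cross terms in $\langle f,hf\rangle$ vanish. Thus $\langle f,hf\rangle\ge(B-2)\norm{f_0}^2-2\tau\norm f^2$, and $\norm{f_0}\ge\norm{(1-\pi)f}$.

\emph{Many particles.} We use the Jordan-Wigner transformation, with annihilation operators $c(f)$, $c_x=c(\delta_x)$, and second quantization maps $\Gamma$ and $\dG$. It gives
\[
H_0:=-\sum_x(\mathsf a_x^*\mathsf a_{x+1}+\hc)+\sum_xv_x\nn_x+\Delta\sum_x\nn_x\nn_{x+1}=\dG(h)+\Delta\sum_xZ_x^*Z_x,
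\]
where $Z_x=c_{x+1}c_x$. Let $\tilde V=\Gamma(\tilde\Phi)$, an isometry defined on $n$ spins. Put $P=\tilde V\tilde V^*$ and $\mc N=\dG(1-\pi)$, so that $\mc N\ge Q=1-P$. With $f_x=\pi\delta_x$ and $f_x^\perp=\delta_x-f_x$,
\[
Z_x=c(f_{x+1})c(f_x)+c_{x+1}c(f_x^\perp)-c(f_x)c(f_{x+1}^\perp).
\]
The first term has norm at most $\norm{f_x\wedge f_{x+1}}$. Now $f_x=\Phi(\Phi^*\Phi)^{-1}\Phi^*\delta_x$, and $\Phi^*\delta_x$, $\Phi^*\delta_{x+1}$ are supported on a common pair $\{j,j+1\}$. Their determinant is $\varphi_j(x)\varphi_{j+1}(x+1)-\varphi_{j+1}(x)\varphi_j(x+1)=O(\tau)$. So the first term is $O(\tau)$. Since $c(f_x^\perp)P=0$ and $\sum_xc(f_x^\perp)^*c(f_x^\perp)=\mc N$, it follows that
\[
\norm{Z_xP}=O(\tau),\qquad\sum_xZ_x^*Z_x\le6\mc N+O(N\tau^2).
\]
Combining this with \eqref{eq:onep} and $B-2-6|\Delta|=1$, we obtain
\begin{equation}\label{eq:manyp}
\begin{gathered}
\tilde V^*H_0\tilde V=-\frac\tau g\sum_j(\mathsf a_j^*\mathsf a_{j+1}+\hc)+O(N\tau^2),\\
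\norm{H_0P}=O(N\tau),\qquad H_0\ge Q-O(N\tau).
\end{gathered}
\end{equation}

\emph{Fields.} Let $\chi_j$ be the normalized restriction of $\varphi_j$ to $|x-jL|<L/2$, and let $V$ be the second quantization of $e_j\mapsto\chi_j$. The supports are disjoint and ordered, so $V$ is a block isometry in the spin picture. From $\norm{\chi_j-\tilde\Phi e_j}=O(\tau^{1/2})$ we get $\norm{V-\tilde V}=O(n^2\tau^{1/2})$. With $\xi=\chi_j(jL)\ge g^{-1/2}$,
\[
V^*\mathsf a_{jL}V=\xi\,\mathsf a_j,\qquad V^*\nn_{jL}V=\xi^2\nn_j .
\]
Hence there are terms $u_j'$ at the wells with $V^*u_j'V=u_j$ and $\norm{u_j'}=O(M)$.

Set $\la=\kappa_0g/\tau$ and $H'=\la H_0+\sum_ju_j'$. By \eqref{eq:manyp},
\[
\norm{\tilde V^*H'\tilde V-H}=O(M^4L\tau^{1/2}),\qquad\norm{QH'P}=O(M^2L),\qquad QH'Q\ge\tfrac\la2Q,
\]
the last once $M^2L\tau$ is small. Apply Lemma \ref{lem:schur} with $W=0$, $K=\la^{-1}QH'Q$ and $\eta=O(M^4L\tau^{1/2})$, and then replace $\tilde V$ by $V$. This gives \eqref{eq:sim} for $L$ equal to a sufficiently large multiple of $\log(M/\delta)$. For this $L$, the prefactor $\la$ is polynomially bounded. The fields in $H'/\la$ are bounded by a constant depending only on $J$, since $0\le v_x\le B$ and $\norm{u_j'}/\la=O(M\tau)$.
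\end{proof}

\subsection{The Hubbard chain}\label{ss:hubbard}

Consider $N$ electrons on $N$ sites with Hamiltonian
\begin{equation}\label{eq:hubbard}
-\sum_{x=1}^{N-1}\sum_{s=\uparrow,\downarrow}(c_{x,s}^*c_{x+1,s}+\hc)+U_0\sum_{x=1}^N\nn_{x,\uparrow}\nn_{x,\downarrow}+\sum_{x=1}^Nb_x\cdot\sigma_x,
\end{equation}
where $\sigma_x=\sum_{s,s'}c_{x,s}^*\sigma_{ss'}c_{x,s'}$. The hopping and the repulsion are uniform. We follow the reduction used in two dimensions in \cite{SV}.

\begin{proposition}
The ground state energy problem for \eqref{eq:hubbard}, with $U_0>0$ polynomially bounded and $|b_x|\le1$, is QMA-hard.
\end{proposition}

\begin{proof}
Let $K$ be the number of doubly occupied sites and $Y$ the hopping term. Then $\ker K$ is a chain of $N$ spins, $PYP=0$, and
\[
PYK^{-1}YP=PY^2P=\sum_x(1-\sigma_x\cdot\sigma_{x+1}).
\]
By \eqref{eq:second}, with $U$ equal to the field term plus a constant, we obtain \eqref{eq:final} for any given $H_N(b)$ with $J=(1,1,1)$, shifted to be at least $1$. As in the proof of Theorem \ref{thm:main}(i), the ground state energies agree to any inverse polynomial precision. Up to a constant, $\la^{-1/2}H'$ has the form \eqref{eq:hubbard}, with $U_0=\la^{1/2}$ and fields $\la^{-1/2}b_x$. The claim follows from Corollary \ref{cor:qma}.
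\end{proof}

\section{Appendix: Schur complement bound}

\begin{proof}[Proof of Lemma \ref{lem:schur}]
Let $X=\la^{-1/2}QH'P$ and $K'=\la^{-1}QH'Q$. By \eqref{eq:blocks},
\[
\norm X\le2M,\qquad K'\ge\frac1{2M},\qquad\norm{(K')^{-1}-K^{-1}}\le2M^2\eta .
\]
The Schur complement $\Sigma=PH'P-X^*(K')^{-1}X$ therefore satisfies
\[
\norm{\Sigma-H}\le\eta+8M^4\eta+3M^2\eta\le12M^4\eta\le\frac1{2M}.
\]
Hence $\Sigma\ge1/(2M)$ and $\norm{\Sigma^{-1}-H^{-1}}\le24M^6\eta$. Since $K'$ and $\Sigma$ are positive definite, so is $H'$, and
\[
(H')^{-1}=(P-\Theta)\,\Sigma^{-1}(P-\Theta)^*+\la^{-1}(K')^{-1}Q,\qquad\Theta=\la^{-1/2}(K')^{-1}X .
\]
Here $\norm\Theta\le4M^2\eta\le\frac16$. The first term thus differs from $\Sigma^{-1}P$ by at most $18M^3\eta$. The second has norm at most $2M\eta^2\le\eta$. Adding the three errors gives the claim.
\end{proof}

\end{document}
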